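\documentclass[a4paper,11pt]{article}
\usepackage[top=2.5cm,bottom=2.5cm,left=2.2cm,right=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\normF}[1]{\lVert #1\rVert_F}
\newcommand{\normop}[1]{\lVert #1\rVert_{\mathrm{op}}}
\newcommand{\norm}[1]{\lVert #1\rVert_2}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{\bfseries An absolute bound for sign vectors\\ and the log-rank problem with two messages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-3em}

\begin{abstract}
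We prove that, for $\log r\le k\le r$, the columns of any sign matrix of rank $r$ can be split into $2^{O(k)}$ classes, on each of which there are only $2^{O((r/k)\log^3r)}$ distinct rows. This is optimal for every $k$, apart from the factor $\log^3 r$. Consequently, two messages of total length $O(\sqrt r\log^{3/2}r)$ compute any Boolean function of rank $r$, and the exponent $\frac12$ is best possible for two messages. The main tool is a new absolute bound: an $r$-dimensional space with Krein parameter $q$ contains at most $2^{O((q+1)\log^2r)}$ sign vectors. It also bounds the number of vertex sets of a regular graph that attain the eigenvalue bound for positive discrepancy.

\smallskip
\noindent\textbf{Keywords:} absolute bound, log-rank conjecture, Hadamard product, positive discrepancy
\end{abstract}

\section{Introduction}

A \emph{sign vector} or \emph{sign matrix} is one with all entries in $\{-1,1\}$. Ranks are taken over $\R$, and $\log$ is to base $2$. Replacing a $0$-$1$ matrix $A$ by $2A-J$ changes the rank by at most one, so our results on sign matrices apply to graphs as well.

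Let $M$ be a sign matrix with row set $X$ and column set $Y$. Alice holds $x\in X$, Bob holds $y\in Y$, and they want to find $M(x,y)$. Let $D(M)$ be the number of bits that the best deterministic protocol exchanges in the worst case. Let $D_2(M)$ be the same quantity for protocols with \emph{two messages}: Bob writes to Alice, Alice replies, and then Bob must know the answer.

Xu and Zhou~\cite{XZ} proved that a graph far from every Tur\'an graph has positive discrepancy $\Omega(n^{5/4})$, as conjectured by R\"aty, Sudakov and Tomon~\cite{RST}; see also~\cite{JMTZ,JTY,Yip}. Their theorem shows that a $0$-$1$ matrix which is nearly semidefinite must be very simple. It rests on comparing a matrix with its Hadamard square. The same comparison gives the classical \emph{absolute bound}~\cite{DGS}, by which a spherical two-distance set in $\R^r$ has $O(r^2)$ points. The extremal graphs of de Caen~\cite{Ca} come from sets of this size.

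Without semidefiniteness, the corresponding question is how simple a sign matrix of small rank must be. This is the subject of a conjecture of Lov\'asz and Saks.

\begin{conj}\cite{LS}\label{conj}
Every sign matrix $M$ of rank $r\ge2$ satisfies $D(M)\le(\log r)^{O(1)}$.
\end{conj}

Lovett~\cite{Lov} proved that $D(M)=O(\sqrt r\log r)$. Sudakov and Tomon removed the logarithm by adapting the discrepancy method of~\cite{RST} to matrices.

\begin{thm}\cite{ST}\label{thm:ST}
Every sign matrix $M$ of rank $r$ satisfies $D(M)=O(\sqrt r)$.
\end{thm}

Both proofs find one large constant submatrix and then apply the recursion of Nisan and Wigderson~\cite{NW}, in which the number of rounds grows with $r$. A single message from Alice may need $r$ bits. As far as we know, no bound $o(r)$ was known for any fixed number of messages. The closest result concerns the special matrices $M(x,y)=f(x+y)$ on $\mathbb F_2^n$, for which Sanyal~\cite{San} proved that one message of $O(\sqrt r\log r)$ bits is enough.

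In this paper we settle the problem for two messages, up to logarithmic factors, for all matrices and for every division of the bits between the two players.

\begin{thm}\label{thm:main}
Let $M$ be a sign matrix of rank at most $r$, where $r\ge2$, and let $\log r\le k\le r$. The columns of $M$ can be partitioned into at most $2^{15k}$ classes so that the submatrix formed by any one class has at most $2^{128(r/k)\log^3r}$ distinct rows.
\end{thm}

\begin{prop}\label{prop:lower}
For all positive integers $k$ and $b$, there is a sign matrix of rank at most $kb$ such that every partition of its columns into at most $2^k$ classes has a class with at least $2^{b/2}$ distinct rows.
\end{prop}

\begin{cor}\label{cor:two}
Every sign matrix $M$ of rank at most $r$, where $r\ge2$, satisfies $D_2(M)=O(\sqrt r\log^{3/2}r)$. Some such matrix satisfies $D_2(M)=\Omega(\sqrt r)$.
\end{cor}

Theorem~\ref{thm:main} comes from an absolute bound that needs no semidefiniteness. Let $V\subseteq\R^n$ be a subspace, let $P_V$ be the orthogonal projection onto it, and let $\circ$ denote the entrywise product. We define the \emph{Krein parameter} of $V$ by
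\[
 q(V)=n\cdot\max\bigl\{f^\top(P_V\circ P_V)f:\ f\perp\mathbf 1,\ \norm f\le1\bigr\}.
\]
If $V$ is the $i$th eigenspace of an association scheme, then $q(V)=\max_{j\ne0}q_{ii}^j$ in the usual notation.

\begin{thm}\label{thm:absolute}
A subspace $V\subseteq\R^n$ of dimension $r\ge2$ contains at most $2^{32(q(V)+4)\log^2r}$ sign vectors.
\end{thm}

The trivial bound is $2^r$. The space $V=\R^r$ has $q(V)=r$ and attains it, so the exponent cannot be sublinear in $q(V)$. If the row space of $M$ has Krein parameter $(\log r)^{O(1)}$, then Alice can simply name her row. Hence Conjecture~\ref{conj} holds for all such matrices, with a single message.

We give two further consequences. In a $d$-regular graph $G$ of order $n$, every vertex set $U$ satisfies
\begin{equation}\label{eq:mixing}
 2e(G[U])\le\frac dn|U|^2+\lambda_2(G)\,|U|\left(1-\frac{|U|}{n}\right).
\end{equation}
This is the inequality by which the second eigenvalue bounds the positive discrepancy.

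\begin{cor}\label{cor:graph}
Let $V$ be the space of vectors orthogonal to $\mathbf 1$ in the $\lambda_2(G)$-eigenspace of a regular graph $G$, and let $r=\dim V\ge1$. At most $2^{32(q(V)+6)\log^2(r+1)}$ sets $U$ attain equality in~\eqref{eq:mixing}.
\end{cor}

\begin{cor}\label{cor:fourier}
Let $f:\mathbb F_2^n\to\{-1,1\}$ have Fourier support $\mathcal S$ of size $r\ge2$, and let $q=\max_{t\ne0}|\mathcal S\cap(\mathcal S+t)|$. The span of $\mathcal S$ has dimension at most $32(q+4)\log^2r$.
\end{cor}

We do not prove Conjecture~\ref{conj}, and we do not improve Theorem~\ref{thm:ST} when the number of rounds is unlimited. The gain is that two messages suffice, and that for two messages the bound is nearly exact.

The proof uses no discrepancy estimate. We first minimize an entropy plus a log-determinant, which gives a large set of columns with small Krein parameter. Controlling a covariance matrix by reweighting in this way is in the spirit of Eldan's stochastic localization~\cite{Eld}. We then show that a small tensor power of each row is an approximate common eigenvector of a family of symmetric operators, with the entries of the row as eigenvalues. The operators are long products of copies of one fourth-order cumulant. This construction was suggested by the long chains of Kothari and Manohar~\cite{KM} for locally correctable codes, and Corollary~\ref{cor:fourier} is close in spirit to the bounds in~\cite{KM,AG}. The final count is a form of Nayak's bound for quantum random access codes~\cite{Nay}. All of these steps are proved below.

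Section~\ref{sec:prelim} contains notation and two elementary lemmas. Section~\ref{sec:structure} contains the counting theorem and the choice of columns. The main results are deduced in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

We write $\norm{\cdot}$ for the Euclidean norm of a vector or tensor, and $\normF{\cdot}$ and $\normop{\cdot}$ for the Frobenius and operator norms. For matrices, $\ip{Z}{Z'}=\tr(Z^\top Z')$, and $Z\preceq Z'$ means that $Z'-Z$ is positive semidefinite. We identify $\R^r\otimes\R^r$ with the space of $r\times r$ matrices by $a\otimes b=ab^\top$. The $\ell$th tensor power of a vector $m$ is $m^{\otimes\ell}$.

Let $\nu$ be a probability distribution on a finite set $Y$, and let $v_y\in\R^r$ for $y\in Y$. We write $\E$ for the expectation over $y\sim\nu$ and omit the index $y$ inside it. We call $(\nu,v)$ \emph{$q$-stable} if $\E[vv^\top]\preceq I$ and
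\begin{equation}\label{eq:stable}
 \normF{\E[f\,vv^\top]}^2\le q\,\E[f^2]\qquad\text{for every }f:Y\to\R\text{ with }\E[f]=0.
\end{equation}

The first lemma is the standard maximum volume factorization.

\begin{lemma}\label{lem:factor}
Let $M$ be a sign matrix of rank at most $r$. Then $M$ has at most $2^r$ distinct rows and at most $2^r$ distinct columns. Moreover, $M(x,y)=\ip{u_x}{w_y}$ for some $u_x\in\{-1,1\}^r$ and $w_y\in[-1,1]^r$.
\end{lemma}
\begin{proof}
Let $s$ be the rank. Choose an $s\times s$ submatrix whose determinant has the largest absolute value, and let $y_1,\dots,y_s$ be its columns. Every column of $M$ is a linear combination of these $s$ columns, and by Cramer's rule the coefficients lie in $[-1,1]$. Let $w_y$ list the coefficients for column $y$, and let $u_x=(M(x,y_i))_{i\le s}$. Pad $u_x$ with ones and $w_y$ with zeros to length $r$. Row $x$ is determined by $u_x$, so there are at most $2^r$ distinct rows. Transposing gives the bound for columns.
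\end{proof}

The second lemma counts approximate common eigenvectors. The matrices in it need not commute, and their norms are unrestricted.

\begin{lemma}\label{lem:count}
Let $B_1,\dots,B_t$ be symmetric $N\times N$ matrices and let $\Sigma\subseteq\{-1,1\}^t$. Suppose that for every $\sigma\in\Sigma$ there is a unit vector $\psi_\sigma$ with $\norm{B_i\psi_\sigma-\sigma_i\psi_\sigma}\le\frac1{2t}$ for $i=1,\dots,t$. Then $|\Sigma|\le4N$.
\end{lemma}
\begin{proof}
Let $\Pi_i^{+}$ and $\Pi_i^{-}$ be the spectral projections of $B_i$ for $[0,\infty)$ and $(-\infty,0)$. For $\sigma\in\{-1,1\}^t$, put $\Pi_\sigma=\Pi_t^{\sigma_t}\cdots\Pi_1^{\sigma_1}$. Summing over $\sigma_t$, then over $\sigma_{t-1}$, and so on, we get $\sum_\sigma\Pi_\sigma^\top\Pi_\sigma=I$. Hence $\sum_\sigma\normF{\Pi_\sigma}^2=N$.

Let $\sigma\in\Sigma$. On the range of $\Pi_i^{-\sigma_i}$, every eigenvalue of $B_i$ is at distance at least $1$ from $\sigma_i$. So $\norm{\Pi_i^{\sigma_i}\psi_\sigma-\psi_\sigma}\le\frac1{2t}$. As projections are contractions, the triangle inequality gives $\norm{\Pi_\sigma\psi_\sigma-\psi_\sigma}\le\frac12$. Thus $\normF{\Pi_\sigma}^2\ge\frac14$ for each $\sigma\in\Sigma$, and the lemma follows.
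\end{proof}

\section{Counting rows on a stable set of columns}\label{sec:structure}

\subsection{A counting theorem via tensor powers}

The next theorem allows a small defect in the normalization of the vectors. This is needed because the log-determinant in Section~\ref{sec:choice} has to be regularized.

\begin{thm}\label{thm:count}
Let $r\ge5$, $q\ge4$ and $\frac12\le\kappa\le1$. Let $(\nu,v)$ be $q$-stable in $\R^r$, and put $S=\E[vv^\top]$. Let $\mathcal U$ be a set of unit vectors such that every $m\in\mathcal U$ satisfies
\[
 |\ip{m}{v_y}|=\kappa\ \text{ for all }y\in Y,\qquad \norm{Sm-m}\le r^{-10}.
\]
Let $Y'=\{y\in Y:\norm{v_y}\le r^2\}$. Then there are at most $2^{32q\log^2r}$ distinct vectors $(\ip{m}{v_y})_{y\in Y'}$ with $m\in\mathcal U$.
\end{thm}

We keep the hypotheses of Theorem~\ref{thm:count} throughout this subsection, and put $\zeta=r^{-10}$. Define a linear operator $\Gamma$ on $\R^r\otimes\R^r$ by
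\[
 \Gamma(Z)=\frac12\Bigl(SZS+SZ^\top S-\E\bigl[(v^\top Zv-\ip SZ)\,vv^\top\bigr]\Bigr).
\]
The operator $\Gamma$ is self-adjoint, because $S$ is symmetric and the last term, paired with $Z'$, is the covariance of $v^\top Zv$ and $v^\top Z'v$. It does not depend on any element of $\mathcal U$. For $m\in\mathcal U$, let $P_m=I-mm^\top$, and define
\[
 \Gamma_m(z)=\ip zm\,mm^\top+P_m\,\Gamma\bigl((P_mz)m^\top\bigr)P_m\qquad(z\in\R^r).
\]

\begin{lemma}\label{lem:one}
For $m\in\mathcal U$ and $z\in\R^r$,
\[
 \normF{\Gamma(zm^\top)}\le\sqrt q\,\norm z\quad\text{and}\quad\normF{\Gamma(zm^\top)-\Gamma_m(z)}\le4\zeta\norm z.
\]
\end{lemma}
\begin{proof}
Let $p=Sm$. Then $\norm p\le1$, $\norm{p-m}\le\zeta$ and $\ip pm=\E[\ip mv^2]=\kappa^2$. Put $f(y)=\ip z{v_y}\ip m{v_y}-\ip zp$. Then
\begin{equation}\label{eq:gamma}
 \Gamma(zm^\top)=\frac12\bigl((Sz)p^\top+p(Sz)^\top-\E[f\,vv^\top]\bigr),
\end{equation}
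which is a symmetric matrix. We have $\E[f]=0$ and $\E[f^2]\le\kappa^2\E[\ip zv^2]\le\norm z^2$. So~\eqref{eq:stable} gives
$\normF{\Gamma(zm^\top)}\le(1+\frac12\sqrt q)\norm z\le\sqrt q\,\norm z$.

We now use that $\ip m{v_y}^2=\kappa^2$ for every $y$. If $z=m$, this makes $f$ identically zero. For general $z$, it gives $\E[f\,vv^\top]m=\kappa^2Sz-\ip zp\,p$. Substituting in~\eqref{eq:gamma}, we obtain
\begin{equation}\label{eq:identities}
 \Gamma(mm^\top)=pp^\top,\qquad \Gamma(zm^\top)\,m=\ip zp\,p.
\end{equation}
Let $Z=\Gamma((P_mz)m^\top)$. By~\eqref{eq:identities},
\[
 \Gamma(zm^\top)=\ip zm\,pp^\top+Z,\qquad \norm{Zm}\le|\ip{P_mz}{p-m}|\le\zeta\norm z.
\]
Since $Z$ is symmetric and $Z-P_mZP_m=mm^\top Z+P_mZmm^\top$, we have $\normF{Z-P_mZP_m}\le2\zeta\norm z$. Also $\normF{pp^\top-mm^\top}\le2\zeta$. Adding the two errors proves the second inequality.
\end{proof}

Next we average $\Gamma$ over many copies of $m$, and repeat the averaging with fresh copies. The result extracts the component of $z$ along $m$, although the operator does not know $m$.

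\begin{lemma}\label{lem:chain}
There are an integer $\ell\le30q\log r$ and a linear operator $W$ on $(\R^r)^{\otimes(\ell+1)}$ such that, for all $m\in\mathcal U$ and $z\in\R^r$,
\begin{equation}\label{eq:chain}
 \norm{W(z\otimes m^{\otimes\ell})-\ip zm\,m^{\otimes(\ell+1)}}\le2r^{-5}\norm z.
\end{equation}
The same inequality holds with $W^\top$ in place of $W$.
\end{lemma}
\begin{proof}
Let $b=\lceil4q\rceil\le5q$, $j=\lceil5\log r\rceil\le6\log r$ and $\ell=bj$. Number the tensor factors $0,1,\dots,\ell$, and split the factors $1,\dots,\ell$ into $j$ blocks of size $b$. Let $\Gamma_{0,s}$ denote $\Gamma$ acting on the factors $0$ and $s$. Let $H_i$ be the average of $\Gamma_{0,s}$ over all $s$ in block $i$, and put $W=H_j\cdots H_1$. Each $H_i$ is self-adjoint, so $W^\top=H_1\cdots H_j$. Thus $W^\top$ is obtained from $W$ by relabelling the blocks, and it suffices to consider $W$.

Fix $m\in\mathcal U$. Define $K:\R^r\to(\R^r)^{\otimes(b+1)}$ by
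\[
 Kz=\frac1b\sum_{s=1}^b\Gamma_{0,s}(z\otimes m^{\otimes b}).
\]
The $s$th term has $\Gamma(zm^\top)$ in the factors $0,s$ and has $m$ in every other factor. Define $K_0$ in the same way, with $\Gamma_m(z)$ in place of $\Gamma(zm^\top)$. By Lemma~\ref{lem:one}, $\normop{K-K_0}\le4\zeta$.

We have $K_0m=m^{\otimes(b+1)}$. If $z\perp m$, then $\Gamma_m(z)\in m^\perp\otimes m^\perp$. So the $s$th term of $K_0z$ is orthogonal to $m$ in the factors $0$ and $s$, and equals $m$ in the others. These $b$ terms are pairwise orthogonal, and each has norm at most $\sqrt q\,\norm z$. Therefore
\begin{equation}\label{eq:contract}
 K_0z\in m^\perp\otimes(\R^r)^{\otimes b}\quad\text{and}\quad\norm{K_0z}\le\sqrt{q/b}\,\norm z\le\tfrac12\norm z\qquad(z\perp m).
\end{equation}
In particular, $\normop{K_0}=1$.

When $H_i$ is applied in the computation of $W(z\otimes m^{\otimes\ell})$, block $i$ still contains $m^{\otimes b}$. Hence $W(z\otimes m^{\otimes\ell})$ is obtained from $z$ by applying $K$ to factor $0$ a total of $j$ times, each time creating a new block. Tensoring with an identity preserves operator norms. So replacing every $K$ by $K_0$ changes the result by at most
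\[
 \bigl((1+4\zeta)^j-1\bigr)\norm z\le8j\zeta\norm z\le r^{-5}\norm z.
\]
After this replacement, the component $\ip zm\,m$ of $z$ is sent to $\ip zm\,m^{\otimes(\ell+1)}$. By~\eqref{eq:contract}, the component $P_mz$ is sent to a tensor of norm at most $2^{-j}\norm z\le r^{-5}\norm z$. This proves~\eqref{eq:chain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We may assume that $\mathcal U$ and $Y'$ are nonempty. Choose $y_1,\dots,y_t\in Y'$, with $t\le r$, so that $v_{y_1},\dots,v_{y_t}$ span the same space as $\{v_y:y\in Y'\}$. For $m\in\mathcal U$, let $\sigma_i(m)=\kappa^{-1}\ip m{v_{y_i}}\in\{-1,1\}$. These $t$ signs determine $\ip m{v_y}$ for every $y\in Y'$. So it is enough to count the vectors $\sigma(m)$.

Take $\ell$ and $W$ from Lemma~\ref{lem:chain}. Define $L_i:(\R^r)^{\otimes\ell}\to(\R^r)^{\otimes(\ell+1)}$ by $L_i\phi=\kappa^{-1}W(v_{y_i}\otimes\phi)$. By~\eqref{eq:chain} with $z=v_{y_i}$,
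\[
 \norm{L_im^{\otimes\ell}-\sigma_i(m)\,m^{\otimes(\ell+1)}}\le4r^{-3}.
\]
The transpose $L_i^\top$ applies $\kappa^{-1}W^\top$ and then contracts factor $0$ with $v_{y_i}$. This contraction has norm at most $r^2$. So~\eqref{eq:chain} for $W^\top$, with $z=m$, gives
\[
 \norm{L_i^\top m^{\otimes(\ell+1)}-\sigma_i(m)\,m^{\otimes\ell}}\le4r^{-3}.
\]
On the space $(\R^r)^{\otimes\ell}\oplus(\R^r)^{\otimes(\ell+1)}$, put
\[
 B_i=\begin{pmatrix}0&L_i^\top\\L_i&0\end{pmatrix},\qquad
 \psi_m=\frac1{\sqrt2}\begin{pmatrix}m^{\otimes\ell}\\m^{\otimes(\ell+1)}\end{pmatrix}.
\]
Then $B_i$ is symmetric, $\psi_m$ is a unit vector, and $\norm{B_i\psi_m-\sigma_i(m)\psi_m}\le4r^{-3}\le\frac1{2t}$. By Lemma~\ref{lem:count}, the number of vectors $\sigma(m)$ is at most
\[
 4(r^\ell+r^{\ell+1})\le r^{\ell+2}\le2^{32q\log^2r}.\qedhere
\]
\end{proof}

\subsection{Choosing a stable distribution}\label{sec:choice}

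A given matrix may have a large Krein parameter. We now show that a suitable reweighting of its columns is stable, and that the reweighting does not concentrate on too few of them.

\begin{lemma}\label{lem:class}
Let $r\ge5$ and $q\ge4$. Let $M$ be a sign matrix of rank at most $r$ with column set $Y$. There is a set $Y'\subseteq Y$ with
\[
 |Y'|\ge2^{-2-46(r/q)\log r}\,|Y|
\]
such that the submatrix formed by $Y'$ has at most $2^{32q\log^2r}$ distinct rows.
\end{lemma}
\begin{proof}
Take $u_x$ and $w_y$ from Lemma~\ref{lem:factor}, and let $\tau=r^{-21}$. For a probability distribution $\nu$ on $Y$, define
\[
 C_\nu=\tau I+\sum_y\nu(y)w_yw_y^\top,\qquad
 h(\nu)=\sum_y\nu(y)\ln\bigl(|Y|\nu(y)\bigr),
\]
with $0\ln0=0$, and put
\[
 \Phi(\nu)=q\,h(\nu)+\ln\det(\tau^{-1}C_\nu).
\]
The eigenvalues of $\tau^{-1}C_\nu$ lie in $[1,1+r^{22}]$, so $0\le\ln\det(\tau^{-1}C_\nu)\le23r\ln r$. The function $\Phi$ is continuous on the simplex. Let $\nu$ be a minimizer. Since $h$ vanishes at the uniform distribution,
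\begin{equation}\label{eq:entropy}
 h(\nu)\le23(r/q)\ln r.
\end{equation}

Let $C=C_\nu$ and $v_y=C^{-1/2}w_y$. Then $S=\E[vv^\top]=I-\tau C^{-1}\preceq I$. Suppose that $\E[f]=0$. For small $|t|$, the function $\nu_t=(1+tf)\nu$ is a probability distribution, and
\[
 C_{\nu_t}=C^{1/2}\bigl(I+t\,\E[f\,vv^\top]\bigr)C^{1/2}.
\]
As $t=0$ minimizes $\Phi(\nu_t)$,
\[
 0\le\frac{d^2}{dt^2}\Phi(\nu_t)\Big|_{t=0}=q\,\E[f^2]-\normF{\E[f\,vv^\top]}^2.
\]
Thus $(\nu,v)$ is $q$-stable.

For every row $x$, we have $\norm{C^{1/2}u_x}^2=\tau\norm{u_x}^2+\E[M(x,y)^2]=1+\tau r$. Put $\kappa=(1+\tau r)^{-1/2}$ and $m_x=\kappa C^{1/2}u_x$. Then $m_x$ is a unit vector, $\ip{m_x}{v_y}=\kappa M(x,y)$ for every $y\in Y$, and
\[
 \norm{Sm_x-m_x}=\kappa\tau\norm{C^{-1/2}u_x}\le\sqrt{\tau r}=r^{-10}.
\]
So Theorem~\ref{thm:count} gives the required bound on the number of distinct rows for $Y'=\{y:\norm{v_y}\le r^2\}$.

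It remains to bound $|Y'|$. Since $\E[\norm v^2]=\tr S\le r$, Markov's inequality gives $\nu(Y')\ge\frac12$. The entropy of $\nu$, which equals $\ln|Y|-h(\nu)$, is at most
\[
 \ln2+\nu(Y')\ln|Y'|+(1-\nu(Y'))\ln|Y|.
\]
Hence $\frac12\ln(|Y|/|Y'|)\le h(\nu)+\ln2$, and~\eqref{eq:entropy} completes the proof.
\end{proof}

\section{From stable columns to two messages}\label{sec:main}

\subsection{The partition theorem and its sharpness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $r\le4$, one class suffices by Lemma~\ref{lem:factor}. So let $r\ge5$. We identify equal columns, which leaves at most $2^r$ of them. Let $q=4(r/k)\log r\ge4$.

Apply Lemma~\ref{lem:class}, take the set that it gives as a class, and repeat with the matrix formed by the remaining columns. Each class has at most $2^{32q\log^2r}=2^{128(r/k)\log^3r}$ distinct rows. Each step removes at least a fraction $\delta=2^{-12k-2}$ of the remaining columns. After $\lfloor r/\delta\rfloor$ steps, at most $2^re^{-\delta\lfloor r/\delta\rfloor}<1$ columns remain. As $k\ge\log r\ge1$, the number of classes is at most $r\,2^{12k+2}\le2^{15k}$.
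\end{proof}

The example for the lower bound is a short instance of pointer chasing; compare~\cite{NW2}.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Write $[b]=\{1,\dots,b\}$. Index the rows by pairs $(i,x)\in[k]\times\{-1,1\}^b$ and the columns by $y\in[b]^k$. Put $M((i,x),y)=x_{y_i}$. Every row is a linear combination of the $kb$ indicator functions of the events $y_i=s$, so the rank is at most $kb$.

A partition into at most $2^k$ classes has a class $Y'$ with $|Y'|\ge(b/2)^k$. This class lies in the product of its $k$ coordinate projections. So for some $i$, the set $\{y_i:y\in Y'\}$ has at least $b/2$ elements. For this $i$, the rows $(i,x)$ have at least $2^{b/2}$ distinct restrictions to $Y'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Apply Theorem~\ref{thm:main} with $k=\min\{r,\sqrt r\log^{3/2}r\}$. Bob names the class containing $y$. Alice names the restriction of her row to this class, from which Bob reads off $M(x,y)$. The cost is $O(k+(r/k)\log^3r)=O(\sqrt r\log^{3/2}r)$.

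Conversely, consider a protocol with two messages and at most $c$ bits. Bob's message partitions the columns into at most $2^c$ classes. Alice's reply determines her row on Bob's class, so each class has at most $2^c$ distinct rows. For the matrix of Proposition~\ref{prop:lower} with $k=b=\lfloor\sqrt r\rfloor$, this forces $c\ge b/2$.
\end{proof}

\subsection{The absolute bound and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:absolute}]
A sign vector in $V$ is determined by $r$ suitable coordinates, so there are at most $2^r$ of them. We may therefore assume that $r\ge5$ and $q:=q(V)+4<r$.

Let the columns of an $n\times r$ matrix $Q$ be an orthonormal basis of $V$. Let $v_y$ be $\sqrt n$ times the $y$th row of $Q$, and let $\nu$ be uniform on $Y=\{1,\dots,n\}$. Then $\E[vv^\top]=I$ and $\ip{v_y}{v_{y'}}=n(P_V)_{yy'}$. For $f\perp\mathbf 1$,
\[
 \normF{\E[f\,vv^\top]}^2=f^\top(P_V\circ P_V)f\le q(V)\,\E[f^2].
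\]
So $(\nu,v)$ is $q$-stable. If $\sigma\in V$ is a sign vector, then $m=n^{-1/2}Q^\top\sigma$ is a unit vector with $\ip m{v_y}=\sigma_y$ for all $y$. By Theorem~\ref{thm:count} with $\kappa=1$, the sign vectors of $V$ have at most $2^{32q\log^2r}$ distinct restrictions to $Y'=\{y:\norm{v_y}\le r^2\}$.

It remains to show that the vectors $v_y$ with $y\in Y'$ span $\R^r$, for then the restriction determines $\sigma$. Suppose that a unit vector $z$ is orthogonal to all of them. The function $g=\ip zv^2$ has mean $1$ and is supported on $Y\setminus Y'$, which has measure at most $r^{-3}$. By the Cauchy--Schwarz inequality, $\E[g^2]\ge r^3$. On the other hand, \eqref{eq:stable} with $f=g-1$ gives
\[
 \E[f^2]=z^\top\E[f\,vv^\top]z\le\sqrt{q\,\E[f^2]}.
\]
So $\E[g^2]\le q+1<r+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graph}]
Write $\mathbf 1_U=\frac{|U|}n\mathbf 1+z$ with $z\perp\mathbf 1$. Equality holds in~\eqref{eq:mixing} exactly when $z\in V$. In that case $2\cdot\mathbf 1_U-\mathbf 1$ is a sign vector in $V'=V+\R\mathbf 1$. Since $P_{V'}=P_V+J/n$, where $J$ is the all-ones matrix,
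\[
 P_{V'}\circ P_{V'}=P_V\circ P_V+\frac2nP_V+\frac1{n^2}J.
\]
Hence $q(V')\le q(V)+2$. Now apply Theorem~\ref{thm:absolute} to $V'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fourier}]
Let $V$ be spanned by the characters in $\mathcal S$. The character $t$ is an eigenvector of $2^n(P_V\circ P_V)$ with eigenvalue $|\mathcal S\cap(\mathcal S+t)|$, so $q(V)=q$. Every translate of $f$ is a sign vector in $V$. Translation by $a$ fixes $f$ exactly when $a$ is orthogonal to $\mathcal S$. So $f$ has $2^d$ distinct translates, where $d$ is the dimension of the span of $\mathcal S$. Theorem~\ref{thm:absolute} gives $d\le32(q+4)\log^2r$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AG} O. Alrabiah, V. Guruswami, Near-tight bounds for 3-query locally correctable binary linear codes via rainbow cycles, Proc. FOCS 2024.
\bibitem{Ca} D. de Caen, Large equiangular sets of lines in Euclidean space, Electron. J. Combin. 7 (2000), R55.
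\bibitem{DGS} P. Delsarte, J. M. Goethals, J. J. Seidel, Spherical codes and designs, Geom. Dedicata 6 (1977), 363--388.
\bibitem{Eld} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, Geom. Funct. Anal. 23 (2013), 532--569.
\bibitem{JTY} O. Janzer, I. Tomon, F. Yip, Tight bounds for positive discrepancy via eigenvalues, arXiv:2609.37961.
\bibitem{JMTZ} Z. Jin, A. Milojevi\'c, I. Tomon, S. Zhang, From small eigenvalues to large cuts, and Chowla's cosine problem, arXiv:2509.03490.
\bibitem{KM} P. K. Kothari, P. Manohar, An exponential lower bound for linear 3-query locally correctable codes, Proc. STOC 2024.
\bibitem{LS} L. Lov\'asz, M. Saks, Lattices, M\"obius functions and communication complexity, Proc. FOCS 1988, 81--90.
\bibitem{Lov} S. Lovett, Communication is bounded by root of rank, J. ACM 63 (2016), Article 1.
\bibitem{Nay} A. Nayak, Optimal lower bounds for quantum automata and random access codes, Proc. FOCS 1999, 369--376.
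\bibitem{NW2} N. Nisan, A. Wigderson, Rounds in communication complexity revisited, SIAM J. Comput. 22 (1993), 211--219.
\bibitem{NW} N. Nisan, A. Wigderson, On rank vs.\ communication complexity, Combinatorica 15 (1995), 557--565.
\bibitem{RST} E. R\"aty, B. Sudakov, I. Tomon, Positive discrepancy, MaxCut, and eigenvalues of graphs, arXiv:2311.02070.
\bibitem{San} S. Sanyal, Fourier sparsity and dimension, Theory Comput. 15 (2019), 1--13.
\bibitem{ST} B. Sudakov, I. Tomon, Matrix discrepancy and the log-rank conjecture, arXiv:2311.18524.
\bibitem{XZ} L. Xu, B. Zhou, Positive discrepancy of graphs far from Tur\'an graphs, arXiv:2610.02681.
\bibitem{Yip} F. Yip, Lower bounds for the magnitude of the minimum eigenvalue of graphs with applications to MaxCut and Chowla's cosine problem, arXiv:2610.01657.
\end{thebibliography}

\end{document}
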